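\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Oo}{\mathcal{O}}
\DeclareMathOperator{\br}{br}

\begin{document}
\title{Surface lattices and topological unknotting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57K45; Secondary 57K40, 11E39}
\keywords{Knotted surfaces, four-manifolds, Hermitian forms}

\begin{abstract}
  Conway and Powell have shown that a locally flat surface with knot
  group $\Z$ in a simply connected four-manifold is governed by a
  Hermitian form over $\Z[t,t^{-1}]$. We classify these forms, apart
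  from the definite ones of genus zero, by working modulo each prime in
  turn. It follows that every closed orientable locally flat surface in
  $S^4$ with group $\Z$ is topologically unknotted; genus 1 and 2 were
  the open cases. The same holds in any closed simply connected
  four-manifold if the genus is positive or the manifold is indefinite.
  We also show that every indefinite nonsingular Hermitian form over
  $\Z[t,t^{-1}]$ is extended from $\Z$. Hence a closed oriented
  four-manifold with fundamental group $\Z$ that is indefinite, or
  smooth, has $S^1\times S^3$ as a topological connected summand.
\end{abstract}

\maketitle

\section{Surface lattices}
In \cite{CP}, Conway and Powell reduce the isotopy problem for locally
flat surfaces with knot group $\Z$ to the isometry problem for certain
Hermitian forms, which we call surface lattices. They solve it, and so
unknot the surface, for surfaces of genus at least 3 in $S^4$. Here we
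solve it for every positive genus and every closed simply connected
ambient manifold, and in genus zero when the manifold is indefinite. The
algebraic result is Theorem \ref{thm:main}, and its topological
consequences are Theorems \ref{thm:split} and \ref{thm:unknot}.

Our plan has a loose parallel in Litherland's study \cite{L} of quandle cocycle
invariants. He reduces the Alexander module modulo a prime $p$, so as to
work over a principal ideal domain. He then recognizes the weight of a
coloring as the value of a Hermitian form, and chooses a basis in which
nothing is left of the form but its rank. We too shall work with a
Hermitian form modulo $p$, and find coordinates in which nothing is left
of a vector of weight zero but its value at $t=1$. Such vectors describe
the ways in which a lattice can be altered at $p$, and this will let us
return to the integers. (The Gauss sums of \cite{L} are not needed.)

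Put $\Lambda=\Z[t,t^{-1}]$ and $\Lambda_p=\F_p[t,t^{-1}]$, with the
involution $\bar t=t^{-1}$. All finitely generated projective
$\Lambda$-modules are free \cite{Sw}. We set $x=t+t^{-1}$ and
$\delta=1-t$, so that
\begin{equation}\label{eq:delta}
  \bar\delta=-t^{-1}\delta,\qquad
  \delta+\bar\delta=\delta\bar\delta=2-x.
\end{equation}
A symmetric Laurent polynomial is a polynomial in $x$. If it is
divisible by $\delta$, it is therefore $\delta\bar\delta$ times a
symmetric one. A vector in a free module is primitive if its coordinates
generate the unit ideal. Direct sums of modules with forms are
orthogonal.

By a lattice we mean a finitely generated free $\Lambda$-module $L$ with
a nondegenerate Hermitian form $\lambda$, linear in the first variable.
We regard $L$ as lying in $V=L\otimes\Q(t)$, and put
$L^\#=\{\,y\in V\mid\lambda(y,L)\subseteq\Lambda\,\}$. We call $L$ a
surface lattice if
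\begin{equation}\label{eq:surface}
  \delta L^\#\subseteq L\subseteq L^\#.
\end{equation}
Setting $t=1$ gives an integral symmetric form on $L(1)=L/\delta L$. We
write $y(1)$ for the image of $y\in L$, and $L_0$ for the quotient of
$L(1)$ by its radical. Every basis of $L(1)$ lifts to a basis of $L$, as
one sees by applying an integer matrix to any basis of $L$.

\begin{lemma}\label{lem:genus}
  A surface lattice $L$ has determinant $\pm(\delta\bar\delta)^g$ for
  some $g\geq0$, and $L^\#/L\cong(\Lambda/\delta)^{2g}$. The radical of
  $L(1)$ has rank $2g$, and $L_0$ is unimodular.
\end{lemma}
\begin{proof}
  The determinant divides a power of $\delta$, so it is
  $\pm t^j\delta^r$. Since it is symmetric, $r=-2j$, and we put $g=-j$.
  The module $L^\#/L$ is finitely generated over $\Lambda/\delta=\Z$. If
  $y\in L^\#$ and $py\in L$, then $y\in L$, because $\delta y\in L$ and
  $p$ and $\delta$ have no common factor. Hence $L^\#/L$ is free
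  abelian, and tensoring with $\Q$ shows that its rank is $2g$. It is
  also the cokernel of the form on $L(1)$, which gives the last
  assertions.
\end{proof}

We call $g$ the genus of $L$. The surface lattices of genus 0 are just
the nonsingular Hermitian forms. The simplest one of genus 1 is the
plane $\Hh$ with basis $e,f$ and
\[
  \lambda(e,e)=\lambda(f,f)=0,\qquad\lambda(e,f)=\delta.
\]
It satisfies $\Hh^\#=\delta^{-1}\Hh$. If $N$ is a $\Z$-lattice with a
symmetric form, we write $N_\Lambda$ for the Hermitian form
$N\otimes\Lambda$, and say that it is extended from $\Z$. A surface
lattice is standard if it is isometric to $M_\Lambda\oplus\Hh^g$ with
$M$ unimodular. In that case $M\cong L_0$.

We shall need the following variants of Eichler's transformations. Let
$N$ be any integral $\Z$-lattice, and write an element of
$N_\Lambda\oplus\Hh$ as $v=ae+bf+w$, with $w\in N_\Lambda$. For
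$u\in N_\Lambda$ and $s\in(1+t^{-1})\Z[x]$, put
\begin{equation}\label{eq:moves}
  \begin{split}
    T_{u,s}(v)&=\bigl(a-\lambda(w,u)+bs-b\lambda(u,u)\bigr)e+bf
      +(w+b\bar\delta u),\\
    S(v)&=be-taf+w.
  \end{split}
\end{equation}

\begin{lemma}\label{lem:moves}
  The maps $T_{u,s}$ and $S$ are isometries of $N_\Lambda\oplus\Hh$, and
  they do not change $w(1)$.
\end{lemma}
\begin{proof}
  Both maps are bijective, and the statement about $w(1)$ is clear. For
  $S$, note that $\lambda(-tf,e)=\delta$. The map $T_{u,s}$ fixes $e$,
  sends $w$ to $w'=w-\lambda(w,u)e$, and sends $f$ to
  $f'=f+\bar\delta u+\bigl(s-\lambda(u,u)\bigr)e$. We have
  $\lambda(w',f')=\delta\lambda(w,u)-\lambda(w,u)\delta=0$. Also
  \[
    \lambda(f',f')=(\delta\bar\delta-\delta-\bar\delta)\lambda(u,u)
      +s\delta+\overline{s\delta}=0,
  \]
  by \eqref{eq:delta} and because $s\delta\in(t^{-1}-t)\Z[x]$. The other
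  products are evidently preserved.
\end{proof}

\section{Their normal form}
We shall compare lattices by Kneser's method of neighbors \cite{Kn}. Fix
a prime $p$, and let $\Oo$ be the localization of $\Lambda$ at the prime
ideal $p\Lambda$. It is a discrete valuation ring with residue field
$\F_p(t)$, and $\delta$ is a unit in it. For a lattice $L$ we put
$L_{(p)}=L\otimes\Oo$, so that $L=L[1/p]\cap L_{(p)}$. If $L$ is a
surface lattice, then $L_{(p)}$ is self-dual.

Let $Y\subset V$ be a self-dual $\Oo$-lattice, and let $v\in Y-pY$
satisfy $\lambda(v,v)\in p^2\Oo$. Put
\[
  Y^v=\{\,y\in Y\mid\lambda(y,v)\in p\Oo\,\}+\Oo p^{-1}v.
\]
The form is $\Oo$-valued on $Y^v$, and the first summand has colength 1
in both $Y$ and $Y^v$. Hence $Y^v$ is self-dual too. When $Y=L_{(p)}$,
we call $L[1/p]\cap Y^v$ a $p$-neighbor of $L$.

\begin{theorem}\label{thm:main}
  Let $L$ be a surface lattice of genus $g$. If $g\geq1$, or if $L_0$ is
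  indefinite, then $L\cong(L_0)_\Lambda\oplus\Hh^g$.
\end{theorem}
\begin{proof}
  Suppose first that $g=1$, and put $J=(L_0)_\Lambda\oplus\Hh$. By Lemma
  \ref{lem:rational} below, $L\otimes\Q$ is the sum of a form extended
  from $\Q$ and some copies of $\Hh\otimes\Q$. The determinant shows
  that there is one copy, and setting $t=1$ identifies the other summand
  with the extension of $L_0\otimes\Q$. We may therefore assume that
  $L\otimes\Q=J\otimes\Q$. By Lemma \ref{lem:chain}, $L$ is reached from
  $J$ by passing to a neighbor finitely many times. By Lemma
  \ref{lem:neighbor}, each lattice along the way is standard.

  The cases $g\geq2$ follow by induction from Lemma \ref{lem:up}, and
  the case $g=0$ is Lemma \ref{lem:down}.
\end{proof}

For $g=0$, Hambleton and Teichner \cite{HT} proved this when the rank of
$L_0$ exceeds the absolute value of its signature by at least 6. They
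also found a definite nonsingular form of rank 4 that is not extended
from $\Z$, so the hypothesis of the theorem cannot be omitted. The
descent from $\Q$ to $\Z$ one prime at a time resembles Seshadri's proof
that projective $\Z[t]$-modules are free, and the next lemma is an
analogue of Harder's theorem on forms over a polynomial ring. See
\cite{Lam} for both.

\begin{lemma}\label{lem:rational}
  Let $R=\Q[t,t^{-1}]$, and let $L$ be a lattice over $R$ satisfying
  \eqref{eq:surface}, the dual being taken over $R$. Then $L$ is the sum
  of a form extended from $\Q$ and copies of $\Hh\otimes\Q$.
\end{lemma}
\begin{proof}
  Orthogonal summands inherit \eqref{eq:surface}. It is therefore enough
  to split off one non-zero summand of the required kind when $L$ has
  rank $n>0$.

  Write vectors as rows, and let $G$ be the Gram matrix. Its determinant
  is a constant times $(\delta\bar\delta)^g$ with $2g\leq n$, and so has
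  a pole of order $g$ at $t=\infty$. Let $\Oo_\infty\subset\Q(t)$ be the
  local ring at $\infty$, and put $\Gamma=\Oo_\infty^nG^{-1}$. For large
  $m$, the module $\Gamma$ lies in $t^m\Oo_\infty^n$ with codimension
  $mn+g$ over $\Q$. The vectors in $\Q[t]^n$ of degree at most $m$ form
  a subspace of dimension $mn+n$, so some non-zero $y$ among them lies
  in $\Gamma$. The entries of both $yG$ and $\bar y$ are in
  $\Q[t^{-1}]$. Thus $\lambda(y,y)$ is a symmetric element of
  $\Q[t^{-1}]$, that is, a constant. If it is not zero, $Ry$ splits off.

  Otherwise $L$ contains a primitive vector $e$ with $\lambda(e,e)=0$.
  Choose $\xi\in L^\#$ with $\lambda(e,\xi)=1$. Then
  $f=\bar\delta\xi$ is in $L$, and $\lambda(e,f)=\delta$. So the ideal
  $\lambda(e,L)$ is $R$ or $\delta R$. In the first case, take $f_1\in L$
  with $\lambda(e,f_1)=1$. Then $e$ and
  $f_1-\frac12\lambda(f_1,f_1)e$ span a hyperbolic plane, which is
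  extended from $\Q$ and splits off.

  In the second case, $e$ and $f$ both lie in $L\cap\delta L^\#$. Hence
  $\lambda(f,f)=\delta\bar\delta c$ with $c$ symmetric, and by
  \eqref{eq:delta} the vectors $e$ and $f-ce$ span a copy $P$ of
  $\Hh\otimes\Q$. Since $\lambda(L,P)\subseteq\delta R$, orthogonal
  projection to $P\otimes\Q(t)$ takes $L$ into $\delta P^\#=P$. So $P$
  splits off.
\end{proof}

\begin{lemma}\label{lem:chain}
  A $p$-neighbor of a surface lattice is a surface lattice of the same
  genus. If $J$ and $L$ are surface lattices in $V$ with
  $J\otimes\Q=L\otimes\Q$, there is a finite sequence from $J$ to $L$ in
  which each term is a neighbor of the one before.
\end{lemma}
\begin{proof}
  Let $Y$ be any self-dual $\Oo$-lattice in $V$, and put
  $J'=J[1/p]\cap Y$. This module lies between $p^kJ$ and $p^{-k}J$ for
  some $k$, and has $J'[1/p]=J[1/p]$ and $J'_{(p)}=Y$. It is therefore
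  finitely generated, and is the intersection of its localizations at
  the primes of height one. Such a module is reflexive
  \cite[Ch.~VII, \S4]{B}. As $\Lambda$ has global dimension 2, it is
  projective, and hence free. Its dual is $J^\#[1/p]\cap Y$, so it
  satisfies \eqref{eq:surface}. Inverting $p$ shows that it has the same
  genus as $J$.

  The lattices $J$ and $L$ agree after finitely many primes are
  inverted, and we may treat these primes one after another. So it is
  enough to join two self-dual $\Oo$-lattices $Y$ and $Y'$ by steps of
  the form $Y\mapsto Y^v$. We use induction on the length of
  $Y'/(Y\cap Y')$. If this is zero, then $Y=Y'$. Otherwise take
  $y\in Y'-Y$, and let $k\geq1$ be least such that $v=p^ky$ lies in $Y$.
  Then $v\notin pY$ and $\lambda(v,v)\in p^2\Oo$. The lattice $Y^v$
  contains $Y\cap Y'$. It also contains $p^{k-1}y$, which is in $Y'$ but
  not in $Y$. Thus replacing $Y$ by $Y^v$ lowers the length.
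\end{proof}

\section{Null vectors modulo $p$}
Let $N$ be an integral $\Z$-lattice, not necessarily unimodular. Let
$W_0$ be the quotient of $N/pN$ by its radical, and put
\begin{equation}\label{eq:W}
  W=(W_0\otimes\Lambda_p)\oplus\Hh/p\Hh.
\end{equation}
The group $E$ generated by the isometries \eqref{eq:moves} of
$N_\Lambda\oplus\Hh$ acts on $W$. The action is given by the same
formulas, and all parameters $u\in W_0\otimes\Lambda_p$ and
$s\in(1+t^{-1})\F_p[x]$ occur.

For non-zero $a\in\Lambda_p$, let $\br(a)$ be the difference between the
highest and lowest exponents in $a$, and put $\br(0)=-1$. With this
function, $\Lambda_p$ is a Euclidean ring. The first step in the
following proof is in the spirit of Cassels' descent for sums of squares
of polynomials \cite{Ca}.

\begin{lemma}\label{lem:null}
  Let $v=ae+bf+w$ be a primitive element of $W$ with $\lambda(v,v)=0$.
  Some element of $E$ takes $v$ to a unit multiple of $e$ if $w(1)=0$,
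  and to a unit multiple of the constant vector $w(1)\in W_0$ otherwise.
\end{lemma}
\begin{proof}
  We change $v$ repeatedly by elements of $E$, keeping the names $a$,
  $b$ and $w$ for its components. By Lemma \ref{lem:moves}, $w(1)$ never
  changes.

  Suppose that $b\neq0$, and put $r=w/b$ and $\theta=\delta a/b$, with
  coefficients in $\F_p(t)$. The equation $\lambda(v,v)=0$ reads
  \begin{equation}\label{eq:theta}
    \theta+\bar\theta=-\lambda(r,r).
  \end{equation}
  The map $T_{u,0}$ adds $\bar\delta u$ to $r$, and $\bar\delta u$ can
  be any vector of Laurent polynomials that vanishes at $t=1$. Since we
  are free to choose its constant term, we can use it to cancel the
  polar parts of $r$ at $0$ and $\infty$. The form on $W_0$ has constant
  coefficients, so $\lambda(r,r)$ is then regular at $0$ and $\infty$.

  Next, $T_{0,s}$ leaves $r$ alone and adds $s\delta$ to $\theta$. Here
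  $s\delta$ can be any linear combination of the elements $t^k-t^{-k}$,
  so we can make $\theta$ regular at $\infty$. By \eqref{eq:theta},
  $\bar\theta$ is then regular at $\infty$, which means that $\theta$ is
  regular at $0$. Hence $a/b=\theta/\delta$ is regular at $0$ and
  vanishes at $\infty$. Thus, without changing $b$, we have arranged
  that
  \begin{equation}\label{eq:reduced}
    \br(a)<\br(b),\quad\text{and $w/b$ is regular at $0$ and $\infty$.}
  \end{equation}
  Applying $S$ now lowers $\br(b)$. By repeating this, we reach $b=0$.

  We claim that we can also make $a$ a unit. If $w=0$, it is one
  already. Otherwise write $w=dw_1$ with $d\in\Lambda_p$ and $w_1$
  primitive. Then $\lambda(w_1,w_1)=0$, and $a$ and $d$ are coprime.
  Since $W_0$ is nondegenerate, $\lambda(w_1,u)$ takes every value in
  $\Lambda_p$. So a suitable $T_{u,0}$ changes $a$ by any multiple of
  $d$, while fixing $w$ and $b=0$. On the other hand, for $u=cw_1$,
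  \[
    S^{-1}T_{u,0}S(ae+dw_1)=ae+(d+c\delta a)w_1.
  \]
  If $d\neq0$, the first operation can achieve $\br(a)<\br(d)$. If
  $a\neq0$, the second can achieve $\br(d)<\br(\delta a)$, that is,
  $\br(d)\leq\br(a)$. Using them alternately, we reach $d=0$ or $a=0$.
  In the first case $a$ is a unit. In the second $d$ is a unit, and one
  more operation gives $a=1$. This proves the claim.

  Apply $S$, so that $b$ is a unit, and arrange \eqref{eq:reduced} once
  more. Then $a=0$. Also, $w_0=w/b$ is a vector of Laurent polynomials
  without poles, so it is the constant $w(1)/b(1)$. A further
  application of $S$ gives $v=b(e+w_0)$. If $w_0=0$, we have finished.
  If not, choose $u\in W_0$ with $\lambda(w_0,u)=1$. Then
  $T_{u,0}(v)=bw_0$.
\end{proof}

Because $\Lambda_p$ is a principal ideal domain, every line in
$W\otimes\F_p(t)$ is spanned by a primitive element of $W$. We shall
apply the lemma first to a standard lattice, and then to a rescaled
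lattice that contains its neighbor.

\begin{lemma}\label{lem:neighbor}
  Every $p$-neighbor of a standard lattice of genus $1$ is standard.
\end{lemma}
\begin{proof}
  Let $J=M_\Lambda\oplus\Hh$ with $M$ unimodular, put $Y=J_{(p)}$, and
  let $J'=J[1/p]\cap Y^v$. The image of $v$ spans a null line in $Y/pY$.
  By Lemma \ref{lem:null} with $N=M$, we may assume, after applying an
  isometry of $J$, that this line is spanned by one of the following:
  \begin{enumerate}
    \item the vector $e$;
    \item a vector $m\in M-pM$ with $\lambda(m,m)\in p\Z$.
  \end{enumerate}
  Put $N=M$ in case (1), and $N=M+\Z p^{-1}m$ in case (2). In both cases
  put $e'=p^{-1}e$ and
  \[
    A=N_\Lambda\oplus(\Lambda e'+\Lambda f).
  \]
  Then $A[1/p]=J[1/p]$, and $A_{(p)}$ contains both $Y$ and $Y^v$.

  Give $A$ the form $p\lambda$. This is integral on $N$, and makes
  $e',f$ the basis of a copy of $\Hh$. So we have a module $W$ as in
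  \eqref{eq:W}, and a group $E$ acting on it. The elements of $E$ are
  isometries of $(V,\lambda)$ that preserve $A$, and we are free to
  apply them to $J'$.

  Let $B$ be the dual of $A_{(p)}$ with respect to $\lambda$. Then
  $pA_{(p)}\subseteq B\subseteq Y\subseteq A_{(p)}$, and $B/pA_{(p)}$ is
  the radical of $p\lambda$ on $A_{(p)}/pA_{(p)}$. Hence
  $A_{(p)}/B=W\otimes\F_p(t)$. Since $Y$ is self-dual, the dimension of
  this space is twice that of $A_{(p)}/Y$. So $W_0$ has dimension 0 in
  case (1), and 2 in case (2). Since $Y^v$ is self-dual, it contains
  $B$, and the subspace $U=Y^v/B$ satisfies $U=U^\perp$.

  We claim that an element of $E$ takes $U$ to the span of $e'$ and a
  subspace $U_0$ of $W_0$. In case (1), $U$ is a line, and this is Lemma
  \ref{lem:null}. In case (2), $U$ is a plane, and by that lemma we may
  assume that it contains either $e'$ or a non-zero $w_0\in W_0$. If it
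  contains $e'$, then it lies in $e'^\perp$, which is spanned by $e'$
  and $W_0$. It therefore contains a primitive
  $w\in W_0\otimes\Lambda_p$. As $w(1)\neq0$, a second use of the lemma
  puts us in the other situation.

  Suppose then that $w_0\in U$. Since $\dim W_0=2$, the space
  $w_0^\perp$ is spanned by $w_0$, $e'$ and $f$. Thus $U$ is spanned by
  $w_0$ and a null line in the span of $e'$ and $f$. By Lemma
  \ref{lem:null} with $N=0$, this line can be moved to that of $e'$ by a
  product of maps $T_{0,s}$ and $S$. These fix $W_0$, and the claim
  follows.

  Let $M'\subseteq N$ be the inverse image of $U_0$. The image of $J'$
  under our element of $E$ agrees with
  \[
    M'_\Lambda\oplus(\Lambda e'+\Lambda pf)
  \]
  both after inverting $p$ and after localizing at $p\Lambda$, so the
  two lattices are equal. The second summand is a copy of $\Hh$ for the
  form $\lambda$, since $\lambda(e',pf)=\delta$. Finally, $J'$ is a
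  surface lattice, so $M'$ is unimodular by Lemma \ref{lem:genus}.
\end{proof}

\section{Other genera}
Theorem \ref{thm:main} is now proved in genus 1. To pass to the other
genera, we alter a lattice at $\delta$ instead of at $p$.

\begin{lemma}\label{lem:up}
  Let $g\geq2$. If all surface lattices of genus $g-1$ are standard,
  then so are all those of genus $g$.
\end{lemma}
\begin{proof}
  Let $L$ have genus $g$. Choose a basis $y_1,\dots,y_n$ with $y_1(1)$
  in the radical of $L(1)$, and let $y_1^*,\dots,y_n^*$ be the dual
  basis of $L^\#$. Let $J$ have the basis
  $\delta^{-1}y_1,y_2,\dots,y_n$. Every $\lambda(y_1,y_i)$ is divisible
  by $\delta$, and $\lambda(y_1,y_1)$ by $\delta\bar\delta$. Hence
  $L\subseteq J\subseteq J^\#\subseteq L^\#$, and $J$ is a surface
  lattice. Its determinant shows that it has genus $g-1$. So
  $J=M_\Lambda\oplus\Hh^{g-1}$ with $M$ unimodular.

  The vector $\eta=\bar\delta y_1^*$ lies in $L$ by \eqref{eq:surface}.
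  The map $J\to\Z$ given by $y\mapsto\lambda(y,\eta)(1)$ is onto, and
  its kernel is $L$. In particular, $\lambda(\eta,\eta)(1)=0$. Let
  $m\in M$ be the component of $\eta(1)$ in $M$. The form on $\Hh$
  vanishes at $t=1$, so the same map is given by
  $y\mapsto\lambda(y,m)(1)$. Therefore $\lambda(m,m)=0$, and there is an
  $m'\in M$ with $\lambda(m,m')=1$. Write
  $M=M'\oplus(\Z m+\Z m')$. Then
  \[
    L=M'_\Lambda\oplus(\Lambda m+\Lambda\bar\delta m')\oplus\Hh^{g-1}.
  \]
  By \eqref{eq:delta}, the vectors $m$ and
  $\bar\delta m'-\lambda(m',m')m$ identify the middle summand with
  $\Hh$.
\end{proof}

\begin{lemma}\label{lem:down}
  A surface lattice $L$ of genus $0$ with $L(1)$ indefinite is extended
  from $\Z$.
\end{lemma}
\begin{proof}
  An indefinite unimodular $\Z$-lattice contains a primitive null vector
  \cite[Ch.~V]{Se}. So we may choose a basis $y_1,\dots,y_n$ of $L$ whose
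  dual basis has $\lambda(y_1^*,y_1^*)(1)=0$. Let $J$ have the basis
  $\delta y_1,y_2,\dots,y_n$. Then $J^\#$ has the basis
  $\bar\delta^{-1}y_1^*,y_2^*,\dots,y_n^*$. Since $J$ contains
  $\delta L$ and $y_1^*$, it is a surface lattice, and its genus is 1.
  Hence $J=M_\Lambda\oplus\Hh$ with $M$ unimodular.

  Both $L/J$ and $J^\#/L$ are infinite cyclic groups, and
  $J^\#/J=\delta^{-1}\Hh/\Hh$. It follows that
  \[
    L=M_\Lambda\oplus P,\qquad P=\Hh+\Lambda\xi,\qquad
    \xi=\delta^{-1}(ae+bf),
  \]
  where $a$ and $b$ are coprime integers. Modulo $\delta$, the isometry
  $T_{0,s}$ with $s=k(1+t^{-1})$ replaces $(a,b)$ by $(a+2kb,b)$, and
  $S$ replaces it by $(b,-a)$. If $b\neq0$, the first operation can
  achieve $|a|\leq|b|$, and if the inequality is strict, the second
  lowers $|b|$. So we may assume that $b=0$ or $|a|=|b|=1$.

  If $b=0$, then $P$ is the hyperbolic plane on $\delta^{-1}e$ and $f$.
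  Otherwise $\lambda(\xi,\xi)=ab=\pm1$ by \eqref{eq:delta}. Then $P$ is
  the sum of two nonsingular forms of rank 1, and these are extended
  because the only symmetric units of $\Lambda$ are $\pm1$.
\end{proof}

\section{Surfaces and four-manifolds}
Manifolds in this section are connected and oriented. They are
topological, and surfaces are locally flat, unless we say that they are
smooth.

Let $Z$ be a closed four-manifold with $\pi_1(Z)\cong\Z$. The equivariant
intersection form makes $L=H_2(Z;\Lambda)$ a nonsingular lattice, and
$L(1)$ is the ordinary intersection form. By the classification of
Freedman and Quinn \cite[10.7A]{FQ} (see also \cite{SW}), $Z$ is
homeomorphic to $(S^1\times S^3)\mathbin\#X$ for some simply connected
$X$ if and only if $L$ is extended from $\Z$. By the results of \cite{HT}
quoted above, this holds when $b_2(Z)-|\sigma(Z)|\geq6$, and can fail
when $Z$ is definite. Friedl, Hambleton, Melvin and Teichner \cite{FHMT}
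conjectured that it holds for every smooth $Z$.

\begin{theorem}\label{thm:split}
  Let $Z$ be a closed four-manifold with $\pi_1(Z)\cong\Z$. If $Z$ is
  indefinite, or if it is smooth, then $H_2(Z;\Lambda)$ is extended from
  $\Z$. Hence $Z$ is homeomorphic to the connected sum of
  $S^1\times S^3$ and a simply connected manifold.
\end{theorem}
\begin{proof}
  The indefinite case is Theorem \ref{thm:main} with $g=0$. Suppose that
  $Z$ is smooth and, after a choice of orientation, positive definite.
  Put $L=H_2(Z;\Lambda)$. Since $H_1(Z;\Lambda)=0$, the second homology
  of the $m$-fold cyclic cover of $Z$ is $L/(t^m-1)L$. Its intersection
  form is the one described in the appendix, and is positive definite.
  Donaldson's theorem \cite{D} says that a closed smooth positive
  definite four-manifold, with any fundamental group, has an
  intersection form with an orthonormal basis. The result now follows
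  from Lemma \ref{lem:definite}.
\end{proof}

Now let $X$ be a closed simply connected four-manifold. A $\Z$-surface
is a closed surface $\Sigma\subset X$ with $\pi_1(X-\Sigma)\cong\Z$. We
call it unknotted if it is topologically ambiently isotopic to the
standard surface of the same genus in a four-ball in $X$.

We recall what we need from \cite[\S\S3 and 5]{CP}. A $\Z$-surface of
genus $g$ is null-homologous, and its exterior $X_\Sigma$ has boundary
$\Sigma\times S^1$. The module $L_\Sigma=H_2(X_\Sigma;\Lambda)$ is free,
and its intersection form is nondegenerate with cokernel
$H_1(\Sigma\times S^1;\Lambda)\cong(\Lambda/\delta)^{2g}$. Thus
$L_\Sigma$ is a surface lattice of genus $g$. The inclusion of $X_\Sigma$
in $X$ identifies $(L_\Sigma)_0$ with $H_2(X)$. Theorem 1.4 of \cite{CP}
says that two $\Z$-surfaces of the same genus are ambiently isotopic if
there is an isometry between their lattices that induces the identity on
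$H_2(X)$.

\begin{theorem}\label{thm:unknot}
  Let $\Sigma$ be a $\Z$-surface of genus $g$ in a closed simply
  connected four-manifold $X$. Then $\Sigma$ is unknotted if $g\geq1$,
  if $X$ is indefinite, or if $X$ and $\Sigma$ are smooth.
\end{theorem}
\begin{proof}
  We first show that $L_\Sigma$ is standard. In the first two cases this
  is Theorem \ref{thm:main}. In the third we may assume that $g=0$.
  Surgery on $\Sigma$ then gives a smooth manifold
  $Z=X_\Sigma\cup(S^1\times D^3)$ with $\pi_1(Z)\cong\Z$ and
  $H_2(Z;\Lambda)\cong L_\Sigma$, and Theorem \ref{thm:split} applies.

  So there is an isometry $L_\Sigma\to H_2(X)_\Lambda\oplus\Hh^g$. It
  induces an isometry of $H_2(X)$. By composing with the extension to
  $\Lambda$ of the inverse of that isometry, we may suppose that it
  induces the identity. The standard surface of genus $g$ is a
  $\Z$-surface satisfying the same hypotheses, so the same is true of
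  its lattice. The criterion of Conway and Powell completes the proof.
\end{proof}

\begin{corollary}\label{cor:sphere}
  A closed orientable locally flat surface in $S^4$ is unknotted if and
  only if the fundamental group of its complement is infinite cyclic.
\end{corollary}
\begin{proof}
  The condition is clearly necessary. It is sufficient by
  \cite[11.7A]{FQ} in genus 0, and by Theorem \ref{thm:unknot} in
  positive genus.
\end{proof}

\begin{remark}
  For $g\geq3$, the corollary is Theorem 1.1 of \cite{CP}. Surfaces in
  manifolds with $b_2-|\sigma|\geq6$ were studied by Sunukjian
  \cite{Su}. Hillman and Kawauchi \cite{HK} asserted the corollary in
  every genus, using a splitting theorem \cite{K1} to which the example
  in \cite{HT} is a counterexample. Kawauchi later published revised
  arguments for the two cases of Theorem \ref{thm:split}
  \cite{K2,K3}. As far as we know, his argument in the indefinite case
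  has not been confirmed. Conway and Powell, who discuss this history,
  leave genus 1 and 2 open. Our proofs do not depend on
  \cite{HK,K1,K2,K3}.
\end{remark}

\appendix
\section{Definite forms}
Let $L$ be a nonsingular lattice with $L(1)$ positive definite, and let
$G$ be its Gram matrix. Since $\det G=1$, the matrix $G(\omega)$ is
positive definite at every point $\omega$ of the unit circle. By
compactness, $G(\omega)\geq\kappa I$ for some fixed $\kappa>0$.

Put $L_m=L/(t^m-1)L$. We give it the integral form $y\cdot y'$ that is
the sum of the coefficients of the powers $t^{jm}$ in $\lambda(y,y')$.
If $y=\sum_{j=0}^{m-1}y_jt^j$ with $y_j\in\Z^n$, then
\begin{equation}\label{eq:parseval}
  y\cdot y=\frac1m\sum_{\omega^m=1}\lambda(y,y)(\omega)
    \geq\kappa\sum_j|y_j|^2.
\end{equation}
In particular, $L_m$ is positive definite. The idea of testing these
lattices against Donaldson's theorem comes from \cite{FHMT}, and the
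same route to the smooth definite case is taken in \cite{K3}. We include
a proof of the algebraic step for completeness.

\begin{lemma}\label{lem:definite}
  If every $L_m$ has an orthonormal basis, then so does $L$.
\end{lemma}
\begin{proof}
  Assume that $L\neq0$. Let $d$ bound the absolute values of the
  exponents in $G$. Take $m>d/\kappa$, and let $y\in L_m$ have
  $y\cdot y=1$. By \eqref{eq:parseval}, at most $1/\kappa$ of the $y_j$
  are non-zero. Hence, among their indices in $\Z/m$, there is a cyclic
  gap of length greater than $d$. After multiplying by a power of $t$,
  we can therefore lift $y$ to an element of $L$ with exponents between
  $0$ and $m-d-1$. The exponents in $\lambda(y,y)$ are then less than
  $m$ in absolute value, so its constant term is $y\cdot y=1$.

  The constant term of $\lambda$ is its average over the unit circle,
  and is a positive definite integral form on the abelian group $L$. For
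  $k\neq0$, the vectors $y$ and $t^ky$ have length 1 in this form, and
  $t^ky\neq\pm y$. By the Cauchy--Schwarz inequality they are
  orthogonal. Thus $\lambda(y,y)=1$, and $L=\Lambda y\oplus L'$.

  In $L_m$, for any $m$, the summand coming from $\Lambda y$ is spanned
  by vectors of length 1. Up to sign, these belong to the given
  orthonormal basis. So each $L'_m$ has an orthonormal basis, and the
  lemma follows by induction on the rank.
\end{proof}

\end{document}
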